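\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\renewcommand{\H}{\mathbb H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Newforms away from the cusps]{On the order of vanishing of newforms\\ away from the cusps}
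\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the ramification of a modular parametrization $X_0(N)\to E$, where $E/\Q$ is an elliptic curve of conductor $N$, at every point of $X_0(N)$. We prove that the squares of the multiplicities of the critical points add up to $O(N\log^3N)$, which is best possible apart from the logarithms. In particular, every ramification index is $O(N^{1/2}\log^{3/2}N)$. We deduce that almost all critical points have degree at least $N^{1/3-\eps}$ over $\Q$.

These results come from a theorem on the zeros of any modular form with small integer coefficients. In that generality the exponent $1/2$ is sharp. The theorem also gives a non-vanishing result for central values of Rankin--Selberg $L$-functions. The proof compares two estimates for a $p$-adic intersection number, one from the Eichler--Shimura congruence and one from the product formula.
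\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Consider a modular parametrization $\varphi\colon X_0(N)\to E$, defined over $\Q$, of an elliptic curve $E$ of conductor $N$. Write $e_\varphi(x)$ for its ramification index at a point $x$, and call $x$ \emph{critical} if $e_\varphi(x)>1$. The Riemann--Hurwitz formula says that
\begin{equation}\label{e:RH}
\sum_{x\in X_0(N)(\C)}(e_\varphi(x)-1)=2g-2,
\end{equation}
where the genus $g$ of $X_0(N)$ satisfies $N\ll g\ll N\log\log N$. Mazur and Swinnerton-Dyer \cite{MSD} began the study of the critical points, and showed that those on the imaginary axis bound the analytic rank of $E$. Critical points have since been computed for many curves \cite{delaunay,chen,wang}.

The ramification at the cusps is understood. Brunault \cite{brunault} observed experimentally that $e_\varphi(x)$ divides $24$ when $x$ is a cusp, and Corbett and Saha \cite{CS} proved this by computing local Whittaker newforms. But there are only $O(N^{1/2+\eps})$ cusps, so they account for a negligible part of \eqref{e:RH}. At the other points there is no product formula for the coefficients of the newform. At a CM point, for instance, the Taylor coefficients are governed by central values of $L$-functions. As far as we know, no bound $e_\varphi(x)=o(N)$ valid at all points has been available. We prove the following.

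\begin{theorem}\label{t:main}
For every $E$, $N$ and $\varphi$ as above,
\begin{equation}\label{e:main}
\sum_{x\in X_0(N)(\C)}(e_\varphi(x)-1)^2\ll N(\log N)^3 .
\end{equation}
Consequently:
\begin{enumerate}
\item $e_\varphi(x)\ll N^{1/2}(\log N)^{3/2}$ for every point $x$;
\item if $g\ge2$, then $\varphi$ has $\gg N/(\log N)^3$ distinct critical points.
\end{enumerate}
The implied constants are absolute.
\end{theorem}

By \eqref{e:RH}, the left side of \eqref{e:main} is at least $2g-2$. So, up to logarithms, it is as small as it would be if all critical points were simple.

One would also like to know how the critical points fall into Galois orbits, since the traces of their images generate the \emph{critical subgroup} of $E(\Q)$. For the curves of rank two and conductor below $1000$, Chen \cite{chen} found that, apart from some CM points, these orbits are very large, and he used this to show that the critical subgroup is finite. We obtain a general result in the direction of his observation.

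\begin{corollary}\label{c:degree}
For all $D\ge1$ and $\eps>0$,
\[
\sum_{[\Q(x):\Q]\le D}(e_\varphi(x)-1)\ll_\eps N^{1/2+\eps}D^{3/2}.
\]
In particular, as $N\to\infty$, all but $o(g)$ of the $2g-2$ critical points have degree at least $N^{1/3-\eps}$ over $\Q$.
\end{corollary}

Away from the cusps, Theorem \ref{t:main} follows from a statement about modular forms that need not be eigenforms. Let $F$ be a non-zero holomorphic modular form of even weight $k\ge2$ on $\Gamma_0(N)$. For $x\in Y_0(N)(\C)=\Gamma_0(N)\backslash\H$, let $\ord_xF$ be the order of vanishing of $F$ at any point of $\H$ above $x$. Given $H\ge1$, we say that $F$ has \emph{size at most $H$} if, for every $\gamma\in\SL_2(\Z)$, the Fourier coefficients of $F|_k\gamma$ are algebraic integers and
\[
|(F|_k\gamma)(z)|\le H^k\qquad\text{for }\im z\ge\tfrac12 .
\]

\begin{theorem}\label{t:forms}
If $F$ has size at most $H$ and its Fourier coefficients at infinity are rational, then
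\[
\sum_{x\in Y_0(N)(\C)}(\ord_xF)^2\ll k^2N(\log kN)^2\log(kNH),
\]
with an absolute implied constant.
\end{theorem}

If $f$ is a normalised newform, then $N^kf$ has size $(kN)^{O(1)}$; see Lemma \ref{l:newsize}. This leads to the following bound, in which the field of coefficients is arbitrary.

\begin{theorem}\label{t:newforms}
Let $f_1,\dots,f_d$ be the Galois conjugates of a normalised newform of weight $k$ on $\Gamma_0(N)$. Then, with an absolute implied constant,
\[
\sum_{x\in Y_0(N)(\C)}\Big(\frac1d\sum_{i=1}^d\ord_xf_i\Big)^2\ll k^2N(\log kN)^3.
\]
\end{theorem}

At Heegner points, Waldspurger's formula turns this into a statement about $L$-functions, which we normalise to have centre $1/2$.

\begin{corollary}\label{c:nonvanishing}
Let $f$ be any newform of weight $k$ on $\Gamma_0(N)$. Let $K$ be an imaginary quadratic field of odd discriminant less than $-3$ and of class number $h_K$, in which every prime factor of $N$ splits. Then there are an integer
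\[
0\le n\ll k\,(N/h_K)^{1/2}(\log kN)^{3/2}
\]
and an unramified Hecke character $\chi$ of $K$ with $\chi((\alpha))=(\alpha/|\alpha|)^{k+2n}$, such that $L(1/2,f\times\chi)\neq0$. The implied constant is absolute.
\end{corollary}

The valence formula would give only $n\ll kN\log\log(3N)/h_K$.

Theorem \ref{t:forms} has a classical model. A non-zero root of an integer polynomial of degree $n$ with coefficients of size $n^{O(1)}$ has multiplicity at most $n^{1/2+o(1)}$, and the exponent is optimal; see Bloch and P\'olya \cite{BP} and Bombieri and Vaaler \cite{BV}. Their pigeonhole construction carries over to our setting.

\begin{proposition}\label{p:sharp}
There is an absolute constant $A$ with the following property. For every large prime $N$ that splits in $\Q(\sqrt{-7})$, some non-zero cusp form of weight $12$ on $\Gamma_0(N)$, with rational coefficients and size at most $N^A$, vanishes to order at least $\lfloor\sqrt N\rfloor$ at a point of $Y_0(N)$.
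\end{proposition}

We now outline the proof of Theorem \ref{t:forms}. Let $m(x)=\ord_xF$, let $p\nmid N$ be a prime, and put $\lambda=\lfloor\sqrt p\rfloor$. We divide $F^\lambda$ by the product of the $p+1$ Hecke translates of $F$. The quotient has order $\lambda m-T_pm$, and we estimate the intersection number at $p$ of its zeros with its poles. For a suitable small $p$, most of the $\ell^2$-mass of $m$ sits at zeros of the quotient whose Hecke neighbours include enough poles. By the Eichler--Shimura congruence, a Galois orbit meets each of its Hecke neighbours modulo $p$. This bounds the intersection number from below by a quantity that is \emph{quadratic} in $m$. The product formula bounds it from above by a quantity that is essentially \emph{linear} in $N$. The idea of playing a Frobenius congruence against the product formula is Dobrowolski's \cite{dob}, and Proposition \ref{p:lower} is the modular analogue of his lemma on resultants. The lower bound is proved in \S\ref{s:local} and the upper bound in \S\ref{s:global}.

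We close with some remarks on the scope of these results. Theorem \ref{t:forms} is false if the cusps are included, as the form $N^{12}\Delta(Nz)$ shows; at the cusps, Theorem \ref{t:main} relies on \cite{CS}. At a single non-CM point, a bound like part (1) of Theorem \ref{t:main} can also be extracted from isogeny estimates, as in \S\ref{s:degree}, but that argument gives neither the CM case nor the mean square. Finally, we do not prove that $e_\varphi(x)$ is bounded independently of $E$, as it is at the cusps. By Proposition \ref{p:sharp}, any improvement of the exponent $1/2$ must use more about a newform than the size and integrality of its coefficients.

\subsection*{Notations}
We write $X=X_0(N)$ and $Y=Y_0(N)$ for the coarse modular curves over $\Q$, and $\psi=[\SL_2(\Z):\Gamma_0(N)]$, so that $N\le\psi\ll N\log\log 3N$. The map $j\colon X\to\PP^1$ has degree $\psi$, and $\Q(X)$ consists of the modular functions with rational Fourier coefficients at infinity. We regard $\Qb$ as a subfield of $\C$, and fix an extension to $\Qb$ of each $\ell$-adic absolute value $|\cdot|_\ell$. For $x\in Y(\Qb)$, we let $h(x)$ be the absolute logarithmic Weil height of $j(x)$. The coefficient of a geometric point $x$ in a divisor $A$ is written $A_x$. For real $a$ we put $a^+=\max(a,0)$, and $\log^+a=\log\max(a,1)$. Implied constants are absolute, except that they may depend on $\eps$ where it appears.

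\section{Local computations}\label{s:local}

\subsection{Notations and background}\label{s:background}

\subsubsection{Hecke operators on points}
A point $x\in Y(\Qb)$ is the class of a pair $(E_x,C)$, with $C$ a cyclic subgroup of order $N$ of the elliptic curve $E_x$. The integer $w_x=\frac12\#\Aut(E_x,C)\in\{1,2,3\}$ is the ramification index of $\H\to Y(\C)$ above $x$. For finitely supported real functions on $Y(\Qb)$, put
\[
\langle u,v\rangle=\sum_x\frac{u(x)v(x)}{w_x},\qquad \|u\|^2=\langle u,u\rangle .
\]

Let $p\nmid N$ be a prime. Each of the $p+1$ subgroups $G\subset E_x$ of order $p$ gives a point $x/G=(E_x/G,(C+G)/G)$. Let $t_p(x,y)$ be the number of $G$ with $x/G=y$, and define
\[
(T_pu)(x)=\sum_Gu(x/G)=\sum_yt_p(x,y)u(y).
\]
There are $2w_yt_p(x,y)$ isogenies of degree $p$ from the pair $x$ to the pair $y$. Passing to dual isogenies, we get
\begin{equation}\label{e:symmetry}
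\frac{t_p(x,y)}{w_x}=\frac{t_p(y,x)}{w_y}.
\end{equation}
An isogeny followed by its dual returns to the starting point, so
\begin{equation}\label{e:return}
T_p(T_pu)\ge(p+1)u\qquad\text{whenever }u\ge0.
\end{equation}

\subsubsection{Reduction modulo $p$}
Let $\cX$ be the normalisation of the projective $j$-line over $\Z_{(p)}$ in $\Q(X)$. As $p\nmid N$, it is smooth and proper over $\Z_{(p)}$, with geometrically connected fibres \cite{igusa,DR}. The Eichler--Shimura congruence says that the closure in $\cX\times\cX$ of the $p$-th Hecke correspondence has as its special fibre the sum of the graph of the Frobenius map $\mathrm{Fr}$ and its transpose; see \cite[Chapter 7]{shimura} and \cite[VI.6]{DR}. Hence, for every $x\in Y(\Qb)$ with reduction $\bar x$,
\begin{equation}\label{e:ES}
\sum_G[x/G]\quad\text{reduces to}\quad[\mathrm{Fr}\,\bar x]+p\,[\mathrm{Fr}^{-1}\bar x].
\end{equation}

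Let $A$ be an effective divisor on $X$ defined over $\Q$. We write $\mathcal A$ for its Zariski closure in $\cX$ and $\bar A$ for the special fibre of $\mathcal A$. If $A'$ is another such divisor, disjoint from $A$, we let $(A\cdot A')_p$ be the length over $\Z_{(p)}$ of the finite scheme $\mathcal A\cap\mathcal A'$. This number is non-negative and additive in each variable.

\subsection{A lower bound for intersection numbers}

\begin{proposition}\label{p:lower}
Let $A$ and $A'$ be disjoint effective divisors supported on $Y$ and defined over $\Q$, and let $p\nmid N$. Then
\[
(A\cdot A')_p\ge\frac1{3(p+1)}\sum_{x,y}A_xA'_y\,t_p(x,y).
\]
\end{proposition}

\begin{proof}
Both sides are additive in $A$ and in $A'$, so we may assume that each is a single Galois orbit. The divisor $\sum_{x\in A}\sum_G[x/G]$ is defined over $\Q$. It therefore contains all points $y\in A'$ with the same multiplicity $t=\sum_{x\in A}t_p(x,y)$, and $t\le3(p+1)$ by \eqref{e:symmetry}.

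Since $\bar A$ is defined over $\F_p$, it is fixed by $\mathrm{Fr}$. By \eqref{e:ES}, the divisor $\sum_{x\in A}\sum_G[x/G]$ reduces to $(p+1)\bar A$. So $t\bar A'\le(p+1)\bar A$, and
\[
\min(\bar A,\bar A')\ge\min\Big(\frac t{p+1},1\Big)\bar A'\ge\frac t{3(p+1)}\bar A'.
\]
The length of $\mathcal A\cap\mathcal A'$ is at least that of its special fibre, which is $\deg\min(\bar A,\bar A')$ because the special fibre of $\cX$ is smooth. Finally, $t\deg A'$ is the sum in the statement.
\end{proof}

The divisors to which we apply this will come from the next lemma.

\begin{lemma}\label{l:signs}
Let $m\ge0$ be a finitely supported function on $Y(\Qb)$. Let $p\nmid N$ and $0<\lambda\le\sqrt{p+1}$, and suppose that $\langle m,T_pm\rangle\le\frac\lambda4\|m\|^2$. Then the functions $u=(\lambda m-T_pm)^+$ and $v=(T_pm-\lambda m)^+$ satisfy
\[
\langle u,T_pv\rangle\ge\frac{\lambda(p+1)}8\|m\|^2 .
\]
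\end{lemma}

\begin{proof}
Let $S_0$ be the set of $x$ with $(T_pm)(x)\le\frac\lambda2m(x)$. Outside $S_0$ we have $m^2\le\frac2\lambda\,m\,T_pm$. By the hypothesis, the points outside $S_0$ contribute at most half of $\|m\|^2$.

On $S_0$ we have $u\ge\frac\lambda2m$. Also $v\ge T_pm-\lambda m$ everywhere, so \eqref{e:return} shows that on $S_0$
\[
T_pv\ge(p+1)m-\lambda T_pm\ge\Big(p+1-\frac{\lambda^2}2\Big)m\ge\frac{p+1}2\,m .
\]
Multiply these two bounds and sum over $S_0$. The remaining terms of $\langle u,T_pv\rangle$ are non-negative.
\end{proof}

\subsection{The choice of the prime}

The operator $T_p$ has norm $2\sqrt p$ on a $(p+1)$-regular tree, so the hypothesis of Lemma \ref{l:signs} may fail for a given $p$. We show that it cannot fail for many primes at once unless the support of $m$ is very large. The first step is a standard fact, which for cubes goes back at least to Graham \cite{graham}.

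\begin{lemma}\label{l:trees}
Let $S$ be a finite non-empty set of vertices in a Cartesian product of finitely many trees. The edges with both ends in $S$ can be oriented so that at most $2\log_2\#S$ of them leave any vertex.
\end{lemma}

\begin{proof}
We claim that any $n$ vertices span at most $n\log_2n$ edges. If $n\ge2$, choose a factor in which their projections are not all equal, and an edge of that tree which separates two of the projections. This divides the vertices into two parts, of sizes $1\le n_1\le n_2$. An edge between the parts projects onto the chosen edge and leaves the other coordinates fixed. Each vertex lies on at most one such edge, so there are at most $n_1$ of them. By induction, the total number of edges is at most
\[
n_1\log_2(2n_1)+n_2\log_2n_2\le n\log_2n .
\]
So every non-empty subset of $S$ has a vertex with at most $2\log_2\#S$ neighbours in that subset. Orient those edges away from the vertex, remove it, and repeat.
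\end{proof}

\begin{lemma}\label{l:average}
Let $\cP$ be a set of $r$ odd primes, all at most $Q$ and none dividing $N$. Let $m\ge0$ be supported on a finite non-empty Galois-stable set $S\subset Y(\Qb)$, and put $\kappa=2\log_2(3\#S)$. Then
\[
\sum_{p\in\cP}\langle m,T_pm\rangle\le\Big(2r+2\sqrt{\kappa r(Q+1)}\Big)\|m\|^2 .
\]
\end{lemma}

\begin{proof}
Put $t=\sum_{p\in\cP}t_p$, and call $x,y\in S$ \emph{adjacent} if $t(x,y)>0$. Adjacent points are either both CM or both non-CM. Call an adjacent pair \emph{horizontal} if $E_x$ and $E_y$ have CM by the same order; this allows $x=y$. We claim that the other adjacent pairs can be oriented so that
\begin{equation}\label{e:outdegree}
\sum_{y:\,x\to y}t(x,y)\le\kappa\qquad\text{for every }x\in S.
\end{equation}

Suppose that $x$ is not CM. A cyclic isogeny $E_x\to E'$ generates $\mathrm{Hom}(E_x,E')\cong\Z$, so distinct cyclic subgroups of $E_x$ have non-isomorphic quotients. Hence the points reached from $x$ by chains of isogenies with degrees in $\cP$ form the Cartesian product of the $(p+1)$-regular trees, $p\in\cP$, and $t$ is the adjacency matrix of this product. Lemma \ref{l:trees} gives \eqref{e:outdegree} on each such product.

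Suppose that $\End(E_x)$ is an imaginary quadratic order of conductor $c$. If $G$ has order $p$, then $\End(E_x/G)$ has conductor $c/p$, $c$ or $pc$. At most one $G$ gives $c/p$, and at most two give $c$; see \cite[\S2]{sutherland}. Orient each non-horizontal pair towards the smaller conductor. The left side of \eqref{e:outdegree} is then at most the number $\nu$ of odd primes dividing $c$. The class number of $\End(E_x)$ is at least $\frac c3\prod_{\ell\mid c}(1-1/\ell)\ge2^\nu/3$. It equals the degree of $j(x)$, which is at most $\#S$. So $\nu\le\kappa$, and the claim is proved.

The sum to be estimated is $\sum_{x,y}s(x,y)m(x)m(y)$, where $s(x,y)=t(x,y)/w_x$ is symmetric by \eqref{e:symmetry}. Since $m(x)m(y)\le\frac12(m(x)^2+m(y)^2)$, the horizontal pairs contribute at most $2r\|m\|^2$. By Cauchy--Schwarz, the other pairs contribute at most
\[
2\Big(\sum_{x\to y}s(x,y)m(x)^2\Big)^{1/2}\Big(\sum_{x\to y}s(y,x)m(y)^2\Big)^{1/2}.
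\]
The first sum is at most $\kappa\|m\|^2$ by \eqref{e:outdegree}, and the second is at most $r(Q+1)\|m\|^2$.
\end{proof}

\begin{proposition}\label{p:prime}
Let $m$ and $S$ be as in Lemma \ref{l:average}, and let $L\ge3+\log\max(N,\#S)$. There is a prime $p\nmid N$ with $5\le p\ll L\log L$ such that
\[
\langle m,T_pm\rangle\le\tfrac14\lfloor\sqrt p\rfloor\,\|m\|^2 .
\]
\end{proposition}

\begin{proof}
Let $P=cL\log L$, and let $\cP$ be the set of primes in $(P,2P]$ that do not divide $N$. The integer $N$ has at most $2L$ prime factors. So, by Chebyshev's estimates, we can fix the absolute constant $c$ so that $r=\#\cP\ge10^4L$ and $P\ge10^4$. We have $\kappa\le3L$ and $2P+1\le3P$. By Lemma \ref{l:average}, some $p\in\cP$ satisfies
\[
\langle m,T_pm\rangle\le\big(2+6\sqrt{PL/r}\big)\|m\|^2\le\tfrac18\sqrt P\,\|m\|^2\le\tfrac14\lfloor\sqrt p\rfloor\,\|m\|^2.\qedhere
\]
\end{proof}

\section{Global results}\label{s:global}

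\subsection{Modular functions of small height}

It is convenient to work in weight zero. Let $\cR$ be the integral closure of $\Z[j]$ in $\Q(X)$. An element of $\Q(X)$ lies in $\cR$ if and only if its characteristic polynomial over $\Q(j)$ has coefficients in $\Z[j]$. As for modular forms, $\ord_x\xi$ denotes the order of $\xi$ as a function on $\H$. Thus the divisor of zeros of a non-zero $\xi\in\cR$ on the curve $Y$ is
\[
Z(\xi)=\sum_{x\in Y(\Qb)}\frac{\ord_x\xi}{w_x}\,[x].
\]

\begin{defn}
For an integer $k\ge1$ and a real number $B\ge0$, let $\cR(k,B)$ be the set of non-zero $\xi\in\cR$ such that
\[
|\xi(x)|\le e^{kB}\max(1,|j(x)|)^k\qquad\text{for all }x\in Y(\C).
\]
\end{defn}

This set grows with $k$ and with $B$.

\begin{lemma}\label{l:height}
Let $\xi\in\cR(k,B)$.
\begin{enumerate}
\item The function $\xi/j^k$ is integral over $\Z[1/j]$, and $|\xi(x)|_\ell\le\max(1,|j(x)|_\ell)^k$ for every prime $\ell$ and every $x\in Y(\Qb)$.
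\item We have $\deg Z(\xi)\le k\psi$ and $\sum_xZ(\xi)_x\,h(x)\le k\psi B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T^\psi+a_1(j)T^{\psi-1}+\dots+a_\psi(j)$ be the characteristic polynomial of $\xi$. Then $a_i\in\Z[j]$, and $|a_i(j)|\le\binom\psi i(e^B\max(1,|j|))^{ki}$ on $\C$. So $\deg a_i\le ki$, which gives (1).

The polynomial $a_\psi$ is the norm of $\xi$ up to sign, so it is a non-zero integer times $\prod_x(j-j(x))^{Z(\xi)_x}$. Its degree is at most $k\psi$. Its logarithmic Mahler measure is at least the sum of the heights of its roots, and is at most $k\psi B$. This gives (2).
\end{proof}

\begin{lemma}\label{l:weightzero}
If $F$ is as in Theorem \ref{t:forms}, then $F^{12}/\Delta^k\in\cR(k,12\log H+O(1))$.
\end{lemma}

\begin{proof}
The function $\xi=F^{12}/\Delta^k$ lies in $\Q(X)$ and is holomorphic on $\H$. Its characteristic polynomial is $\prod_\gamma(T-\xi\circ\gamma)$, where $\gamma$ runs over $\Gamma_0(N)\backslash\SL_2(\Z)$. The coefficients lie in $\Q[j]$ and their Fourier coefficients are algebraic integers, so they lie in $\Z[j]$. The bound for $|\xi|$ holds because $|\Delta|^{-1}\ll\max(1,|j|)$ on the standard fundamental domain of $\SL_2(\Z)$.
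\end{proof}

\begin{lemma}\label{l:norm}
Let $\xi\in\cR(k,B)$ and $p\nmid N$, and put $\xi_p(x)=\prod_G\xi(x/G)$. Then $\ord_x\xi_p=\sum_G\ord_{x/G}\xi$, and
\[
\xi_p\in\cR\big((p+1)k,\;B+c_1\log p\big)
\]
for an absolute constant $c_1>0$.
\end{lemma}

\begin{proof}
On $\H$ we have $\xi_p(z)=\xi(pz)\prod_{b=0}^{p-1}\xi((z+b)/p)$. This gives the formula for the order, and $\xi_p\in\Q(X)$. The modular polynomial $\Phi_p(j(x),T)=\prod_G(T-j(x/G))$ has coefficients in $\Z[j(x)]$, so every factor of $\xi_p$ is integral over $\Z[j]$. Thus $\xi_p\in\cR$.

The polynomial $\Phi_p$ has degree $p+1$ in each variable, and its coefficients are at most $\exp(O(p\log p))$ in absolute value \cite{cohen}. The Mahler measure of $\Phi_p(j(x),T)\in\C[T]$ is at most the sum of the absolute values of its coefficients. Therefore
\[
\prod_G\max(1,|j(x/G)|)\le\big(p^{c_1}\max(1,|j(x)|)\big)^{p+1},
\]
and the lemma follows.
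\end{proof}

\subsection{An upper bound for intersection numbers}

The two functions in the next proposition may have many zeros in common, so we cannot evaluate one at the zeros of the other. Instead we move the poles of their quotient in a pencil.

\begin{proposition}\label{p:upper}
Let $p\ge5$ be a prime not dividing $N$, and let $\xi_1,\xi_2\in\cR(k,B)$ with $B\ge3+\log\psi$. Let $A$ and $A'$ be the divisors of zeros and of poles of $\xi_1/\xi_2$ on $Y$. Then
\[
(A\cdot A')_p\log p\le3k^2\psi B .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:height}(1), each $\xi_i$ is a global section of the line bundle $j^*\mathcal O(k)$ on $\cX$. The special fibre of $\cX$ is reduced and irreducible. If $\xi_i$ vanishes on it, then $\xi_i/p$ is integral over both $\Z_{(p)}[j]$ and $\Z[1/p][j]$, and so it again lies in $\cR(k,B)$. We may therefore assume that neither $\xi_i$ vanishes on the special fibre. We may also assume that $\rho=\xi_1/\xi_2$ is not constant. Let $A_0\ge A$ and $A_\infty\ge A'$ be its divisors of zeros and of poles on $X$. Then the divisor of $\rho$ on $\cX$ is $\mathcal A_0-\mathcal A_\infty$.

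Choose an integer $1\le c\le10k\psi$ such that
\begin{enumerate}
\item[(a)] $p\nmid c$, and $\rho-c$ does not vanish identically on the special fibre;
\item[(b)] $c$ is not the value of $\rho$ at a cusp or at a point of $Z(\xi_1)$.
\end{enumerate}
This is possible. Indeed, (a) excludes at most two classes modulo $p$, hence at most $4k\psi$ integers, and (b) excludes at most $\psi+k\psi$ integers.

Let $W$ be the divisor of zeros of $\rho-c$ on $X$. By (b), it is supported on $Y$ and disjoint from $Z(\xi_1)$. By (a), the divisor of $\rho-c$ on $\cX$ is $\mathcal W-\mathcal A_\infty$. Locally on $\cX$ we can write $\rho=s_0/s_\infty$, where $s_0$ and $s_\infty$ are equations for $\mathcal A_0$ and $\mathcal A_\infty$. Then $s_0-cs_\infty$ is an equation for $\mathcal W$. Since $s_0$ vanishes on $\mathcal A$ and $c$ is a unit, we have $\mathcal A\cap\mathcal W=\mathcal A\cap\mathcal A_\infty$ as schemes. Hence
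\begin{equation}\label{e:move}
(A\cdot A')_p\le(A\cdot A_\infty)_p=(A\cdot W)_p .
\end{equation}

For each place $\ell\le\infty$ of $\Q$, put
\[
\Lambda_\ell=\sum_xW_x\big(k\log^+|j(x)|_\ell-\log|\xi_1(x)|_\ell\big).
\]
The section $\xi_1$ of $j^*\mathcal O(k)$ cuts out on $\mathcal W$ a subscheme whose length is the valuation of its norm, namely $\Lambda_p/\log p$. This section vanishes on $\mathcal A$, so $(A\cdot W)_p\log p\le\Lambda_p$. By Lemma \ref{l:height}(1) we have $\Lambda_\ell\ge0$ for every prime $\ell$, and by hypothesis $\Lambda_\infty\ge-kB\deg W$. As $W$ is defined over $\Q$, the product formula gives $\sum_{\ell\le\infty}\Lambda_\ell=k\sum_xW_xh(x)$. Therefore
\begin{equation}\label{e:liouville}
(A\cdot W)_p\log p\le k\sum_xW_xh(x)+kB\deg W .
\end{equation}

Finally, $\xi_1-c\xi_2=(\rho-c)\xi_2$, so $W\le Z(\xi_1-c\xi_2)$. We have
\[
\log(1+c)\le\log(11\psi)+\log k\le B+(k-1)\le kB,
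\]
so $\xi_1-c\xi_2\in\cR(k,2B)$. By Lemma \ref{l:height}(2), $\deg W\le k\psi$ and $\sum_xW_xh(x)\le2k\psi B$. Insert these bounds in \eqref{e:liouville} and use \eqref{e:move}.
\end{proof}

\subsection{The proof of Theorem \ref{t:forms}}

Put $\xi=F^{12}/\Delta^k$ and $L=3+\log(k\psi)$. By Lemma \ref{l:weightzero}, we have $\xi\in\cR(k,B)$ for some $B$ with $L\le B\ll\log(kNH)$. Let $m(x)=\ord_x\xi=12\ord_xF$. We may assume that $m\neq0$. The support of $m$ is Galois-stable, and it has at most $k\psi$ points by Lemma \ref{l:height}(2). Let $p\ll L\log L$ be the prime given by Proposition \ref{p:prime}, and put $\lambda=\lfloor\sqrt p\rfloor$.

By Lemma \ref{l:norm}, both $\xi^\lambda$ and $\xi_p$ lie in $\cR((p+1)k,B+c_1\log p)$, and the quotient $\xi^\lambda/\xi_p$ has order $\lambda m-T_pm$. With $u$ and $v$ as in Lemma \ref{l:signs}, its divisors of zeros and of poles on $Y$ are
\[
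A=\sum_x\frac{u(x)}{w_x}[x],\qquad A'=\sum_y\frac{v(y)}{w_y}[y].
\]
Since $w_y\le3$, Proposition \ref{p:lower} and Lemma \ref{l:signs} give
\[
(A\cdot A')_p\ge\frac{\langle u,T_pv\rangle}{9(p+1)}\ge\frac\lambda{72}\|m\|^2 .
\]
On the other hand, Proposition \ref{p:upper} gives
\[
(A\cdot A')_p\le3(p+1)^2k^2\psi\Big(\frac B{\log p}+c_1\Big).
\]
We compare the two bounds, and use $p\ll L\log L$ and $\psi\ll N\log L$. This yields
\[
\sum_xm(x)^2\le3\|m\|^2\ll p^{3/2}k^2\psi B\ll k^2NL^{3/2}(\log L)^{5/2}B\ll k^2NL^2B .
\]
As $L\ll\log kN$, the theorem follows.\qed

\subsection{Proofs of Theorems \ref{t:newforms} and \ref{t:main}}

\begin{lemma}\label{l:newsize}
If $f$ is a normalised newform of weight $k$ on $\Gamma_0(N)$, then $N^kf$ has size at most $(kN)^{O(1)}$.
\end{lemma}

\begin{proof}
By the bounds of \v{C}esnavi\v{c}ius, Neururer and Saha \cite[Theorem 1.3]{CNS}, every Fourier coefficient $a$ of $f$ at every cusp satisfies $\mathrm{val}(a)\ge-k\,\mathrm{val}(N)$, for every $\ell$-adic valuation $\mathrm{val}$ on $\Qb$. (Their result is considerably sharper.) So the coefficients of $N^kf|_k\gamma$ are algebraic integers.

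Let $\gamma\in\SL_2(\Z)$. By the maximum principle, it is enough to bound $f|_k\gamma$ on the line $\im z=\frac12$. After multiplying $\gamma$ on the right by a translation, we may assume that $0\le\operatorname{Re}z\le1$. After multiplying it on the left by an element of $\Gamma_0(N)$, we may assume that its bottom row $(c,d)$ satisfies $c\ge1$, $c\mid N$ and $0\le d<N$. Then $\frac12\le|cz+d|\le3N$, so $y=\im\gamma z\ge1/(18N^2)$. By Deligne's bound, the $n$-th coefficient of $f$ is at most $2n^{k/2}$ in absolute value. Hence
\[
|(f|_k\gamma)(z)|\le2^{k+1}\sum_{n\ge1}n^{k/2}e^{-2\pi ny}\le(kN)^{O(k)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:newforms}]
The form $\prod_{i=1}^dN^kf_i$ has weight $kd$, rational coefficients, and size at most $(kN)^{O(1)}$. Since $d\ll k\psi$, we have $\log(kdN)\ll\log kN$. Apply Theorem \ref{t:forms} and divide by $d^2$.
\end{proof}

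\begin{proof}[Proof of Theorem \ref{t:main}]
An invariant differential on $E$ pulls back to a non-zero multiple of $f(z)\,dz$, where $f$ is the newform of $E$. So, for $x\in Y(\C)$,
\begin{equation}\label{e:index}
e_\varphi(x)-1=\frac{\ord_xf+1}{w_x}-1\le\ord_xf .
\end{equation}
By Theorem \ref{t:newforms} with $k=2$ and $d=1$, these points contribute $O(N(\log N)^3)$ to \eqref{e:main}. There are $O(N^{1/2+\eps})$ cusps, and at each of them $e_\varphi(x)$ divides $24$ by \cite[Theorem 1.1]{CS}. This proves \eqref{e:main}, and hence (1). Part (2) follows from \eqref{e:RH}, \eqref{e:main} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The degrees of the critical points}\label{s:degree}

\begin{lemma}\label{l:CMcount}
The number of CM points of $Y$ of degree at most $D$ over $\Q$ is $O((ND)^\eps D^3)$.
\end{lemma}

\begin{proof}
A CM point $z\in\H$ is a root of a unique positive definite integral form $[Na,b,c]$ with $\gcd(a,b,c)=1$. Its discriminant $\delta$ is the discriminant of the order $\End(E_x,C)$, where $x$ is the image of $z$. By the theory of complex multiplication, $[\Q(x):\Q]$ is at least the class number of this order. So Siegel's theorem gives $|\delta|\le M$, where $M\ll D^{2+\eps}$.

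Fix $\delta$. There are $O(|\delta|^{1/2+\eps})$ classes under $\SL_2(\Z)$ of positive definite forms $Q$ of discriminant $\delta$, primitive or not. The number of points $x$ arising from the class of $Q$ is at most the number of zeros of $Q$ in $\PP^1(\Z/N\Z)$. To count these, let $\ell^n$ exactly divide $N$, and write $Q=\ell^sQ'$ with $Q'$ primitive at $\ell$. If $s\ge n$, there are at most $2\ell^n$ zeros modulo $\ell^n$, and $\ell^{2n}\mid\delta$. If $s<n$, then $Q'$ has $O(\gcd(\delta\ell^{-2s},\ell^{n-s})^{1/2})$ zeros modulo $\ell^{n-s}$, and each of them has $\ell^s$ lifts. In both cases the count is $O(\gcd(\delta,\ell^{2n})^{1/2})$.

So the total number of points is
\[
\ll N^\eps M^{1/2+\eps}\sum_{0<|\delta|\le M}\gcd(\delta,N^2)^{1/2}\ll N^\eps M^{1/2+\eps}\sum_{e\mid N^2}\frac M{e^{1/2}}\ll N^{2\eps}M^{3/2+\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:degree}]
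By \eqref{e:RH}, we may assume that $D\le N$. The cusps contribute $O(N^{1/2+\eps})$, as above. By Lemma \ref{l:CMcount}, Theorem \ref{t:main} and Cauchy--Schwarz, the CM points contribute $O(N^{1/2+\eps}D^{3/2})$.

For the other points we use the isogeny estimate of Gaudron and R\'emond \cite[Th\'eor\`eme 1.4]{GR}. It implies that two geometrically isogenous elliptic curves $E_1$, $E_2$ over a number field of degree at most $D$ are related, over $\Qb$, by an isogeny of degree $\ll D^2(h_1+\log2D)^2$, where $h_1$ is the height of $j(E_1)$. Let $x\in Y(\Qb)$ be a non-CM point of degree at most $D$. Both $E_x$ and $E_x/C$ have models over $\Q(x)$, and the least degree of an isogeny between them is $N$. Hence $1\ll DN^{-1/2}(h(x)+\log N)$. By \eqref{e:index}, these points contribute
\[
\ll DN^{-1/2}\sum_{x\in Y(\Qb)}(\ord_xf)(h(x)+\log N)\ll DN^{-1/2}\psi\log N\ll DN^{1/2+\eps}.
\]
The middle step uses Lemmas \ref{l:newsize}, \ref{l:weightzero} and \ref{l:height}(2).
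\end{proof}

\subsection{Proofs of Corollary \ref{c:nonvanishing} and Proposition \ref{p:sharp}}

\begin{proof}[Proof of Corollary \ref{c:nonvanishing}]
Normalise $f$, and fix an ideal $\mathfrak N$ with $\mathcal O_K/\mathfrak N\cong\Z/N\Z$. As $\mathfrak a$ runs over representatives of the ideal classes of $K$, the Heegner points $x_{\mathfrak a}=(\C/\mathfrak a^{-1},\mathfrak a^{-1}\mathfrak N^{-1}/\mathfrak a^{-1})$ form an orbit of $\Gal(\Qb/K)$ with $h_K$ elements.

Let $\delta_k^nf$ be the $n$-th Maass--Shimura derivative of $f$. We use Waldspurger's formula in the form given in \cite[Theorem 5.4]{BDP}. It says that, for each unramified $\chi$ with $\chi((\alpha))=(\alpha/|\alpha|)^{k+2n}$, the value $L(1/2,f\times\chi)$ is a non-zero multiple of
\[
\Big|\sum_{\mathfrak a}\chi(\mathfrak a)^{-1}b_n(\mathfrak a)\Big|^2,
\]
where $b_n(\mathfrak a)$ is the value of $\delta_k^nf$ at a point of $\H$ above $x_{\mathfrak a}$, multiplied by a non-zero factor independent of $\chi$. For each $n$, these $\chi$ are the twists of one of them by all characters of the class group.

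Suppose that all these $L$-values vanish for $0\le n<m$. By Fourier inversion on the class group, $b_n(\mathfrak a)=0$ for every $\mathfrak a$ and every $n<m$. Now $\delta_k^nf$ is $(2\pi i)^{-n}f^{(n)}$ plus a combination of lower derivatives of $f$. So $\ord_xf\ge m$ at every $x=x_{\mathfrak a}$. Since $f$ has real coefficients, the same holds at the complex conjugates of these points, and hence on a set stable under $\Gal(\Qb/\Q)$. We have $\ord_{\sigma x}f^\sigma=\ord_xf$ for all $\sigma\in\Gal(\Qb/\Q)$, so every conjugate of $f$ vanishes to order at least $m$ on this set. Theorem \ref{t:newforms} now gives $h_Km^2\ll k^2N(\log kN)^3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sharp}]
Let $K=\Q(\sqrt{-7})$. As $N$ splits in $K$ and $h_K=1$, there is a Heegner point $x\in Y(K)$. It is the image of $\gamma z_0$ for some $\gamma\in\SL_2(\Z)$, where $z_0=(1+\sqrt{-7})/2$. Since $j(z_0)=-3375$, the Eisenstein series $E_4$ and $E_6$ do not vanish at $z_0$.

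The number $r$ of normalised newforms $f=\sum a_f(n)q^n$ of weight $12$ on $\Gamma_0(N)$ is $\frac{11}{12}N+O(1)$. By the valence formula, the matrix $(a_f(n))$ with $n\le N+1$ has rank $r$. So among the forms $N^{12}\sum_fa_f(n)f$, $n\le N+1$, we can choose $r$ linearly independent ones, say $F_1,\dots,F_r$. They have rational coefficients, and size $N^{O(1)}$ by Lemma \ref{l:newsize}.

Let $\vartheta$ be the Serre derivative, which acts in weight $\kappa$ as $\frac1{2\pi i}\frac d{dz}-\frac\kappa{12}E_2$. It commutes with the action of $\SL_2(\Z)$, and $12N\vartheta$ preserves the integrality of expansions in $q^{1/N}$. Put $m=\lfloor\sqrt N\rfloor$, and for $0\le n<m$ and $1\le s\le r$ put
\[
\xi_{n,s}=\frac{(E_4E_6)^n}{\Delta^{n+1}}\,(12N\vartheta)^nF_s .
\]
As in Lemma \ref{l:weightzero}, these functions lie in $\cR$. Hence $\xi_{n,s}(x)\in\mathcal O_K$. To bound these values, start with $F_s|_{12}\gamma$ on the disc of radius $\frac12$ about $z_0$, and shrink the radius by $1/(2m)$ at each application of $12N\vartheta$. By Cauchy's inequality, each application multiplies the maximum by $O(Nm)$. So $|\xi_{n,s}(x)|\le N^{O(m)}$.

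The conditions $\sum_sa_s\xi_{n,s}(x)=0$, for $0\le n<m$, are therefore $2m$ linear equations in $a_1,\dots,a_r$, with integer coefficients bounded by $N^{O(m)}$. By Siegel's lemma, they have a non-zero integer solution with
\[
\max_s|a_s|\le\big(rN^{O(m)}\big)^{2m/(r-2m)}\le N^{O(1)}.
\]
The form $F=\sum_sa_sF_s$ is non-zero and has size $N^{O(1)}$. Each $\vartheta^nF$ with $n<m$ vanishes at $x$, so $\ord_xF\ge m$.
\end{proof}

\end{document}
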